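\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ss}{\mathsf{S}}
\newcommand{\s}{\mathsf{s}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\db}{\bar\partial}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Tail}{\operatorname{Tail}}
\newcommand{\re}{\operatorname{Re}}

\title{Debye screening in the two-dimensional Coulomb gas:\\
thermodynamic limit and tail triviality for $0<\beta\le 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

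\begin{document}
\maketitle

\begin{abstract}
We prove that the two-dimensional one-component plasma has a thermodynamic limit,
and that the limit has a trivial tail, at every inverse temperature $0<\beta\le2$.
This was known for $\beta=2$, where the gas is determinantal and the limit is the
Ginibre point process. The main step is a proof of Debye screening. The maximal
correlation between the inside of a disc and the outside of a larger concentric disc
decays exponentially in the width of the annulus between them, at the Debye--H\"uckel
rate, uniformly in the radii and in the number of particles. The proof is a weighted
estimate for the $\db$-operator in $N$ complex variables and uses no small parameter.
For the same range of $\beta$, we deduce the perimeter law for the number variance and
the uniqueness of the minimizer of the Lebl\'e--Serfaty free energy.
\end{abstract}

\section{Introduction}\label{s:1}

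Let $\Ss$ be the space of locally finite configurations $\s=\sum_j\delta_{z_j}$ on $\C$,
with the vague topology. Let $D_r=\{|z|<r\}$. We write $\F_r$ for the $\sigma$-field
generated by the points in $D_r$, and $\T_r$ for the one generated by the points outside
$D_r$. The tail $\sigma$-field is $\Tail(\Ss)=\bigcap_{r}\T_r$.

The two-dimensional Coulomb gas, or one-component plasma, with $N$ particles at inverse
temperature $\beta>0$ is the law $\mu_N$ of $\sum_{j=1}^N\delta_{z_j}$ under
\begin{equation}\label{:11}
\frac1{Z_N}\prod_{j<k}|z_j-z_k|^{\beta}\,
\exp\Big(-\frac\beta2\sum_{j=1}^N|z_j|^2\Big)\,dz_1\cdots dz_N .
\end{equation}
The particles fill the disc $D_{\sqrt N}$ with density $1/\pi$.

For $\beta=2$ the gas is determinantal, and $\mu_N$ converges to the Ginibre point
process \cite{Gin}. H.~Osada and S.~Osada \cite{OO} proved that determinantal point
processes on continuous spaces are tail trivial; see also \cite{BQS,Ly}. Their
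motivation was the infinite system of interacting Brownian particles, whose uniqueness
theory rests on the tail $\sigma$-field \cite{OT}. That system makes sense for other
values of $\beta$, but the determinantal structure does not survive.

On the real line the limit for general $\beta$ is the $\mathrm{Sine}_\beta$ process. It is
the only minimizer of the free energy \cite{EHL}, and its tail triviality has recently
been proved by Assiotis and Suzuki \cite{AsS}. Much less is known in the plane. For
$\beta\ne2$, Armstrong and Serfaty \cite{AS} proved that limit points exist. Lebl\'e
proved that the gas is hyperuniform \cite{Leb1}, and that limit points are translation
invariant and satisfy DLR equations \cite{Leb2}. To our knowledge, there was no
$\beta\neq2$ for which $\mu_N$ was known to converge, or for which the limit points were
known to be tail trivial or to have exponentially decaying correlations.

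We settle these questions in the whole range between infinite temperature and the
Ginibre point. Throughout the paper we assume
\[
0<\beta\le2,
\]
and we put $\omega(t)=2000\,(1+t)e^{-t}$.

\begin{theorem}\label{l:11}
There is a point process $\mu$ on $\C$ with the following properties.
\begin{enumerate}
\item[(1)] For each $r$, $\mu_N$ converges to $\mu$ in total variation on $\F_r$.
\item[(2)] $\mu$ is invariant under the isometries of $\C$ and has intensity $1/\pi$.
\item[(3)] Let $0<r<R$. If $F,G\in L^2(\mu)$ are real, $F$ is $\F_r$-measurable, and $G$ is
$\T_R$-measurable, then
\begin{equation}\label{:12}
|\Cov_\mu(F,G)|\le\omega\big(\sqrt{2\beta}\,(R-r)\big)\sqrt{\Var_\mu F\,\Var_\mu G}.
\end{equation}
\item[(4)] $\mu(A)\in\{0,1\}$ for every $A\in\Tail(\Ss)$.
\end{enumerate}
\end{theorem}

The exponent $\sqrt{2\beta}$ is the inverse screening length predicted by the
Debye--H\"uckel theory. The bound \eqref{:12} needs no regularity of $F$ and $G$, and it
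has no prefactor that grows with $r$.

The proof starts from a factorization. Let $J(\z)=\prod_{j<k}(z_j-z_k)$. The density
\eqref{:11} equals $|J|^2e^{-\varphi}$, where, up to a constant,
\begin{equation}\label{:13}
\varphi(\z)=\frac\beta2\sum_j|z_j|^2+(2-\beta)\sum_{j<k}\log|z_j-z_k| .
\end{equation}
This function is plurisubharmonic precisely when $\beta\le2$. The map $F\mapsto JF$ turns
observables into antisymmetric functions in $L^2(e^{-\varphi})$. If $JF$ is orthogonal to
all entire functions, then $JF=\db^*\alpha$ for a $\db$-closed form
$\alpha=\sum_j\alpha_j\,d\bar z_j$. Rotation invariance reduces every observable to this
case or to its complex conjugate.

The long range of the interaction now disappears from the problem. The logarithm is
harmonic away from the origin, so the complex Hessian of $\varphi$ couples $\alpha_j$ to
$\alpha_k$ only when $z_j=z_k$. What remains is the mass term
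$\frac\beta2\sum_j|\alpha_j|^2$, which comes from the background charge. We multiply each
component $\alpha_j$ by an exponential weight in its own variable $z_j$, and find that
$\alpha_j$ is exponentially small when $z_j$ is far from the region on which $F$ depends.
This gives \eqref{:12} for finite $N$, and for every radial subharmonic potential.

The freedom in the potential gives the limit. We weaken the confinement outside
$D_{\sqrt N}$ until one particle out of $N+1$ escapes. By screening, the bulk hardly
changes along the way, so $\mu_{N+1}$ is close to $\mu_N$ there. A second deformation
leads to the gas on a sphere, whose symmetries give translation invariance.

Several of these ideas have earlier sources. The $L^2$ theory of $\db$ is due to
H\"ormander \cite{Hor}. Berman \cite{Ber} used plurisubharmonicity in the range
$\beta\le2$ to prove deviation inequalities for linear statistics of the Coulomb gas.
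Suzuki \cite{Suz} recently proved a spectral gap for the Ginibre dynamics. Our
Lemma~\ref{l:32} is an inequality of that kind, and we claim no novelty for it.
Covariances are expressed through a Laplacian on one-forms in the work of Helffer and
Sj\"ostrand \cite{HS}. The exponential weights follow Combes and Thomas \cite{CT}, and
were used for Bergman kernels by Delin \cite{Del}. Debye screening was proved by cluster
expansions, at sufficiently weak coupling and for other Coulomb systems, by Brydges and
Federbush \cite{BF}, Imbrie \cite{Imb}, and Yang \cite{Yang}.

Section~\ref{s:2} states the remaining results, Theorems~\ref{l:21}--\ref{l:26}.
Section~\ref{s:3} contains the $\db$-estimates, and Section~\ref{s:4} the two
deformations. Theorem~\ref{l:11} is proved in Section~\ref{s:5}, and its two applications
in Section~\ref{s:6}. Section~\ref{s:7} gives examples.

\section{Set up and main results}\label{s:2}

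For a function $g$ on $\C$ we write $\langle g\rangle$ for the linear statistic
$\s\mapsto\int g\,d\s$. For point processes $\nu,\nu'$ we put
\[
\|\nu-\nu'\|_r=\sup\{|E_\nu F-E_{\nu'}F|\,;\ F\text{ is real and $\F_r$-measurable},\ |F|\le1\}.
\]
The letters $c,C$ denote positive constants that may depend on $\beta$, but not on $N$.

Let $\mu_N^V$ be the point process obtained from \eqref{:11} by replacing $|z_j|^2$ with
$V(z_j)$. We consider potentials that satisfy the following condition.

\smallskip\noindent
(A) $V:\C\to\mathbb R$ is continuous, radial, and subharmonic, and the normalizing
constant of $\mu_N^V$ is finite.

\smallskip\noindent
We say that $\partial\db V\ge\kappa$ on an open set if $V-\kappa|z|^2$ is subharmonic
there. The first theorem is the screening estimate for finitely many particles.

\begin{theorem}\label{l:21}
Assume \emph{(A)}. Let $0<r<R$ and $\kappa>0$, and suppose that $\partial\db V\ge\kappa$ on
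$\{r<|z|<R\}$. Let $F,G\in L^2(\mu_N^V)$ be real, with $F$ measurable for $\F_r$ and $G$
measurable for $\T_R$. Then, under $\mu_N^V$,
\begin{equation}\label{:21}
|\Cov(F,G)|\le\omega\big(\sqrt{2\beta\kappa}\,(R-r)\big)\sqrt{\Var F\,\Var G}.
\end{equation}
\end{theorem}

\begin{theorem}\label{l:22}
Assume \emph{(A)}, and suppose that $\partial\db V\ge\kappa>0$ on $D_R$. Let
$g\in C_c^\infty(D_R)$ be real and radial. Then, under $\mu_N^V$,
\[
\Var\langle g\rangle\le\frac1{2\beta\kappa}\,E\langle|\nabla g|^2\rangle .
\]
\end{theorem}

The thermodynamic limit is approached exponentially fast, up to a logarithmic distance
from the edge.

\begin{theorem}\label{l:23}
There is a point process $\mu$ such that, for all $N$ and all $0<r<\sqrt N$,
\begin{equation}\label{:23}
\|\mu_N-\mu\|_r\le CN^5e^{-\sqrt{2\beta}\,(\sqrt N-r)} .
\end{equation}
\end{theorem}

Let $\sigma_N=\mu_N^U$, where
\begin{equation}\label{:24}
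U(z)=Q\log(1+|z|^2/Q),\qquad Q=N-1+4/\beta .
\end{equation}
The density of $\sigma_N$ is proportional to
\[
\prod_{j<k}\bigg(\frac{|z_j-z_k|^2}{(1+|z_j|^2/Q)(1+|z_k|^2/Q)}\bigg)^{\beta/2}
\prod_j\frac{dz_j}{(1+|z_j|^2/Q)^2}.
\]
Thus $\sigma_N$ is the Coulomb gas on a round sphere, in stereographic projection. It is
invariant under the rotations of the sphere, and in particular under
\begin{equation}\label{:25}
T_a(z)=\frac{z+a}{1-\bar az/Q}\qquad(a\in\C).
\end{equation}
Each of its particles therefore has density $(\pi Q)^{-1}(1+|z|^2/Q)^{-2}$.

\begin{theorem}\label{l:24}
For each $r$, $\|\sigma_N-\mu\|_r\to0$ as $N\to\infty$.
\end{theorem}

\begin{remark}
By \eqref{:23} and Theorem~\ref{l:11}\,(2), the gas $\mu_N$ seen from points $x_N$
converges to $\mu$ whenever $\sqrt{2\beta}\,(\sqrt N-|x_N|)-5\log N\to\infty$. So the limit
is the same everywhere in the bulk, with no averaging over the base point.
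\end{remark}

We give two applications. The first is the perimeter law. Martin and Yalcin \cite{MY}
derived it from clustering hypotheses, and the bound of \cite{Leb1}, valid for all
$\beta$, is $o(r^2)$.

\begin{theorem}\label{l:25}
$\Var_\mu\langle1_{D_r}\rangle\le C(1+r)$ for all $r>0$.
\end{theorem}

Lebl\'e and Serfaty \cite{LS} introduced a free energy on stationary point processes. It
is the sum of $\beta/2$ times the renormalized energy and the specific relative entropy
with respect to the Poisson process. We recall what we need about it in
Section~\ref{s:6}. Its minimizer is unique in one dimension \cite{EHL}; for the question
in two dimensions, see \cite[Section 1.3]{DHLM}.

\begin{theorem}\label{l:26}
Among stationary point processes on $\C$ with intensity $1/\pi$, the free energy at
inverse temperature $\beta$ has exactly one minimizer, namely $\mu$.
\end{theorem}

\section{Proof of Theorems \ref{l:21} and \ref{l:22}}\label{s:3}

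In this section $N$ is fixed. Functions of the configuration are regarded as symmetric
functions of $\z\in\C^N$. We write $\partial_j=\partial/\partial z_j$ and
$\db_j=\partial/\partial\bar z_j$.

\subsection{The $\db$-equation for a smooth weight}

Let $\varphi$ be a smooth real function on $\C^N$. Norms $\|\cdot\|$ and inner products
$(\cdot,\cdot)$ of functions and forms are taken in $L^2(e^{-\varphi}d\z)$. Let $\db$ be
the maximal closed operator, and let $\db^*$ be the adjoint of $\db$ acting on functions.
A \emph{test form} is a form $\alpha=\sum_j\alpha_j\,d\bar z_j$ with
$\alpha_j\in C_c^\infty(\C^N)$. For such a form,
$\db^*\alpha=-\sum_je^{\varphi}\partial_j(e^{-\varphi}\alpha_j)$.

Let $\V$ be the space of $(0,1)$-forms that lie in the domains of both $\db$ and $\db^*$.
On $\V$ we put
\[
\EE(\alpha,\eta)=(\db\alpha,\db\eta)+(\db^*\alpha,\db^*\eta),\qquad
\EE(\alpha)=\EE(\alpha,\alpha).
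\]
We use two standard facts \cite[Lemma 4.1.3 and Section 4.2]{Hor}. First, test forms are
dense in $\V$ for the norm $(\|\alpha\|^2+\EE(\alpha))^{1/2}$. Second, for test forms,
\begin{equation}\label{:31}
\EE(\alpha)=\sum_{j,k}\|\db_k\alpha_j\|^2+\int H_\varphi(\alpha)\,e^{-\varphi}d\z,
\qquad H_\varphi(\alpha)=\sum_{j,k}(\partial_j\db_k\varphi)\,\alpha_j\bar\alpha_k .
\end{equation}

We call $\varphi$ \emph{admissible} if it is symmetric, it is invariant under the rotations
$\z\mapsto e^{it}\z$, the measure $P_\varphi=|J|^2e^{-\varphi}d\z$ is a probability
measure, and
\[
H_\varphi(\alpha)\ge\sum_jh(z_j)|\alpha_j|^2
\]
for a continuous function $h$ with $\inf h>0$. In that case \eqref{:31} and density give
\begin{equation}\label{:32}
\EE(\alpha)\ge\sum_j\int h(z_j)|\alpha_j|^2e^{-\varphi}d\z\ge(\inf h)\,\|\alpha\|^2
\qquad(\alpha\in\V).
\end{equation}
The map $F\mapsto JF$ is an isometry from $L^2(P_\varphi)$ onto $L^2(e^{-\varphi}d\z)$.
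Rotations act unitarily on $L^2(P_\varphi)$, so each $F$ has an orthogonal expansion
$F=\sum_{k\in\mathbb Z}F_k$ with $F_k(e^{it}\z)=e^{ikt}F_k(\z)$.

\begin{lemma}\label{l:31}
Let $\varphi$ be admissible. Let $F\in L^2(P_\varphi)$ be symmetric, with mean zero, and
with $F_k=0$ for all $k>0$. Then there is $\alpha\in\V$ such that $\db\alpha=0$ and
$\db^*\alpha=JF$.
\end{lemma}

\begin{proof}
We first show that $JF$ is orthogonal to every entire function
$u\in L^2(e^{-\varphi}d\z)$. Since $JF$ is antisymmetric and $\varphi$ is symmetric, we may
replace $u$ by its antisymmetrization. Then $u=Jg$ with $g$ entire. The component $g_k$ is
the part of degree $k$ in the Taylor series of $g$. Hence $g_k=0$ for $k<0$, and $g_0$ is
constant. Therefore
\[
(JF,u)=\sum_kE[F_k\bar g_k]=\bar g_0\,E[F]=0 .
\]

Let $\mathcal K$ be the closure of the range of $\db$ on functions. It is the orthogonal
complement of $\ker\db^*$, so $\db^*$ has the same range as its restriction to
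$\mathcal K$. Forms in $\mathcal K$ are $\db$-closed. By \eqref{:32}, this restriction
satisfies $\|\db^*\alpha\|^2\ge(\inf h)\|\alpha\|^2$. The range of $\db^*$ is thus closed,
and it equals the orthogonal complement of the entire functions. So $JF=\db^*\alpha$ for
some $\alpha\in\mathcal K$.
\end{proof}

\begin{lemma}\label{l:32}
Let $\varphi$ be admissible. Let $F$ be real, smooth, symmetric, and rotation invariant,
and suppose that $F$ and its gradient are bounded. Then, under $P_\varphi$,
\[
\Var F\le E\sum_j\frac{|\nabla_jF|^2}{4h(z_j)} .
\]
\end{lemma}

\begin{proof}
We may assume that $E[F]=0$. Let $v=JF$, and take $\alpha$ from Lemma~\ref{l:31}. Then
$\EE(\alpha)=\|v\|^2$ and $\db_jv=J\db_jF$. By the Cauchy--Schwarz inequality and
\eqref{:32},
\[
\|v\|^2=(\alpha,\db v)\le\|v\|\,\Big(E\sum_j\frac{|\db_jF|^2}{h(z_j)}\Big)^{1/2}.
\]
Since $F$ is real, $|\db_jF|^2=|\nabla_jF|^2/4$.
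\end{proof}

\subsection{Regularization of the interaction}

We call $V$ \emph{regular} if it satisfies (A), is smooth, and $\inf\partial\db V>0$. Let
$V$ be regular. We smooth the logarithm in \eqref{:13} by spreading its Laplacian over many
scales. For $n\ge1$ and $w\in\C$, put
\[
\theta_n(w)=\frac1{2n}\sum_{k=n+1}^{2n}\log(|w|^2+4^{-k}),\qquad
\tau_n(w)=\partial\db\theta_n(w)=\frac1{2n}\sum_{k=n+1}^{2n}\frac{4^{-k}}{(|w|^2+4^{-k})^2}.
\]
Then $\theta_n(w)\ge\log|w|$, and $\theta_n(w)\to\log|w|$ for $w\neq0$. We have
$a|w|^2/(|w|^2+a)^2\le\min(a/|w|^2,|w|^2/a)$ for $a>0$. Summing two geometric series gives
\begin{equation}\label{:33}
0\le|w|^2\tau_n(w)\le2/n .
\end{equation}
Let
\[
\varphi_n(\z)=\frac\beta2\sum_jV(z_j)+(2-\beta)\sum_{j<k}\theta_n(z_j-z_k)+c_n,
\]
where $c_n$ normalizes $P_{\varphi_n}$. With $h=\frac\beta2\partial\db V$ we have
\begin{equation}\label{:34}
H_{\varphi_n}(\alpha)=\sum_jh(z_j)|\alpha_j|^2
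+(2-\beta)\sum_{j<k}\tau_n(z_j-z_k)\,|\alpha_j-\alpha_k|^2 .
\end{equation}
Since $\beta\le2$, the weight $\varphi_n$ is admissible. By dominated convergence,
$P_{\varphi_n}$ converges in total variation to the labelled version of $\mu_N^V$.

For a real function $m$ on $\C$, we define
\[
m\alpha=\sum_jm(z_j)\,\alpha_j\,d\bar z_j,\qquad
B_m(\alpha)=\frac14\sum_j\int|\nabla m(z_j)|^2|\alpha_j|^2e^{-\varphi_n}d\z .
\]
Thus each component is multiplied by a function of its own variable.

\begin{lemma}\label{l:33}
Let $m$ be smooth, and let $m$ and $\nabla m$ be bounded. Put
$\delta_n=4N\|\nabla m\|_\infty^2/n$. For the weight $\varphi_n$, the map
$\alpha\mapsto m\alpha$ is bounded on $\V$, and
\begin{align}
\EE(m\alpha)^{1/2}&\le\|m\|_\infty\,\EE(\alpha)^{1/2}
+\big(B_m(\alpha)+\delta_n\|\alpha\|^2\big)^{1/2},\label{:35}\\
\EE(m\alpha)&\le\re\EE(\alpha,m^2\alpha)+B_m(\alpha)+\delta_n\|\alpha\|^2 .\label{:36}
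\end{align}
\end{lemma}

\begin{proof}
By density it is enough to treat test forms. Write $m_j=m(z_j)$. By \eqref{:31} and
\eqref{:34}, $\EE(\alpha)$ is a sum of weighted squared norms of the functions
$\db_k\alpha_j$, $\alpha_j$, and $\alpha_j-\alpha_k$. We have
\begin{align*}
\db_k(m_j\alpha_j)&=m_j\,\db_k\alpha_j+1_{\{j=k\}}\,(\db m)(z_j)\,\alpha_j,\\
m_j\alpha_j-m_k\alpha_k&=m_j(\alpha_j-\alpha_k)+(m_j-m_k)\alpha_k .
\end{align*}
By \eqref{:33},
\begin{equation}\label{:37}
(2-\beta)\,\tau_n(z_j-z_k)\,(m_j-m_k)^2\le\delta_n/N .
\end{equation}
The triangle inequality now gives \eqref{:35}.

For \eqref{:36}, we use the identities
\begin{align*}
|\db_k(m_j\alpha_j)|^2-\re\big[\db_k\alpha_j\,\overline{\db_k(m_j^2\alpha_j)}\big]
&=1_{\{j=k\}}\,|(\db m)(z_j)|^2|\alpha_j|^2,\\
|m_j\alpha_j-m_k\alpha_k|^2
-\re\big[(\alpha_j-\alpha_k)\overline{(m_j^2\alpha_j-m_k^2\alpha_k)}\big]
&=(m_j-m_k)^2\re[\alpha_j\bar\alpha_k].
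\end{align*}
The terms that contain $h$ are the same in $\EE(m\alpha)$ and $\EE(\alpha,m^2\alpha)$.
In the difference $\EE(m\alpha)-\re\EE(\alpha,m^2\alpha)$, the first identity contributes
$B_m(\alpha)$. By \eqref{:37}, the second contributes at most $\delta_n\|\alpha\|^2$.
\end{proof}

\subsection{The weighted estimate}

\begin{lemma}\label{l:34}
Let $V$ be regular, with $\partial\db V\ge\kappa$ on $\{r<|z|<R\}$. Put
$\lambda=\sqrt{2\beta\kappa}$ and $t=\lambda(R-r)$, and suppose that $t\ge4$. The following
holds under $P_{\varphi_n}$ for all sufficiently large $n$. If $F$ is as in
Lemma~\ref{l:31} and is $\F_r$-measurable, and $G\in L^2(P_{\varphi_n})$ is
$\T_R$-measurable, then
\[
|E[F\bar G]|\le32\,t\,e^{4-t}\,E[|F|^2]^{1/2}E[|G|^2]^{1/2}.
\]
\end{lemma}

\begin{proof}
On the annulus we have $h\ge\lambda^2/4$. Put $s=1-1/t$. We choose smooth functions
$\chi,\chi',\psi$ on $\C$ as follows.
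\begin{itemize}
\item $0\le\chi\le1$, $\chi=1$ near $\overline{D_r}$, $\chi=0$ outside $D_{r+1/\lambda}$,
and $|\nabla\chi|\le2\lambda$.
\item $0\le\chi'\le1$, $\chi'=1$ near $D_R^c$, $\chi'=0$ on $D_{R-1/\lambda}$, and
$|\nabla\chi'|\le2\lambda$.
\item $\psi\ge0$, $\psi=0$ on $D_{r+1/\lambda}$, $\psi=t-4$ outside $D_{R-1/\lambda}$, and
$|\nabla\psi|\le s\lambda$.
\end{itemize}
The last choice is possible because $s(t-2)>t-4$. All three gradients vanish off the
annulus. By \eqref{:32}, $B_\chi(\eta)$ and $B_{\chi'}(\eta)$ are at most $4\EE(\eta)$.
Hence \eqref{:35} and \eqref{:32} give, for large $n$,
\begin{equation}\label{:38}
\EE(\chi\eta)^{1/2}\le4\,\EE(\eta)^{1/2},\qquad
\EE(\chi'\eta)^{1/2}\le4\,\EE(\eta)^{1/2}\qquad(\eta\in\V).
\end{equation}

Let $v=JF$ and $v'=JG$. With the other variables fixed, $F$ is constant in $z_j$ on
$\{|z_j|>r\}$, so $v$ is holomorphic in $z_j$ there. Let $\xi$ be a test form such that
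each $\xi_j$ is supported in $\{|z_j|>r\}$. Integration by parts in $z_j$ gives
$(v,\db^*\xi)=0$. We apply this to $\xi=(1-\chi)\eta$, and argue in the same way with $v'$
on $\{|z_j|<R\}$. By density we obtain
\begin{equation}\label{:39}
(v,\db^*\eta)=(v,\db^*(\chi\eta)),\qquad
(v',\db^*\eta)=(v',\db^*(\chi'\eta))\qquad(\eta\in\V).
\end{equation}

Take $\alpha$ from Lemma~\ref{l:31}. Since $\db\alpha=0$, we have
$\EE(\alpha,\eta)=(v,\db^*\eta)$ for all $\eta\in\V$. Put $\tilde\alpha=e^\psi\alpha$. By
\eqref{:32} and the bound on $\nabla\psi$,
\[
B_{e^\psi}(\alpha)\le s^2\,\EE(\tilde\alpha),\qquad
\|\alpha\|^2\le\|\tilde\alpha\|^2\le\EE(\tilde\alpha)/\inf h .
\]
We have $1-s^2\ge1/t$. So \eqref{:36} with $m=e^\psi$ gives, for large $n$,
\[
\frac1{2t}\,\EE(\tilde\alpha)\le\re\EE(\alpha,e^{2\psi}\alpha)
=\re\,(v,\db^*(e^{2\psi}\alpha)).
\]
Since $\chi e^{2\psi}=\chi e^\psi$, the right-hand side equals
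$\re\,(v,\db^*(\chi\tilde\alpha))$ by \eqref{:39}. By \eqref{:38}, this is at most
$4\|v\|\,\EE(\tilde\alpha)^{1/2}$. Therefore
\begin{equation}\label{:310}
\EE(\tilde\alpha)^{1/2}\le8t\,\|v\| .
\end{equation}
Finally, $\chi'\alpha=e^{4-t}\chi'\tilde\alpha$. From \eqref{:39}, \eqref{:38}, and
\eqref{:310} we get
\[
|(v',v)|=|(v',\db^*\alpha)|=e^{4-t}\,|(v',\db^*(\chi'\tilde\alpha))|
\le32\,t\,e^{4-t}\,\|v'\|\,\|v\| .\qedhere
\]
\end{proof}

\noindent{\em Proof of Theorem~\ref{l:21}.}
By truncation we may assume that $F$ and $G$ are bounded. Let
$t=\sqrt{2\beta\kappa}\,(R-r)$. If $t<4$, then $\omega(t)\ge1$ and there is nothing to
prove.

Let $t\ge4$, and suppose first that $V$ is regular. Center $F$ and $G$ under
$P_{\varphi_n}$. Put $F_-=\sum_{k\le0}F_k$ and $F_+=F-F_-$, and define $G_\pm$ in the same
way. Rotations preserve $\F_r$ and $\T_R$. Hence $F_\pm$ are $\F_r$-measurable and $G_\pm$
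are $\T_R$-measurable. Both $F_-$ and $\bar F_+$ satisfy the hypotheses of
Lemma~\ref{l:31}, and
\[
E[FG]=E[F_-\bar G_-]+E[F_+\bar G_+].
\]
We apply Lemma~\ref{l:34} to the pairs $(F_-,G_-)$ and $(\bar F_+,\bar G_+)$, and add the
two bound by the Cauchy--Schwarz inequality. Since $32e^4<2000$, this gives \eqref{:21}
under $P_{\varphi_n}$ for large $n$. We then let $n\to\infty$.

For general $V$, let $V^\varepsilon=V*\varrho_\varepsilon+\varepsilon|z|^2$, where
$\varrho_\varepsilon\ge0$ is a radial mollifier supported in $D_\varepsilon$. By
subharmonicity $V^\varepsilon\ge V$. Thus $V^\varepsilon$ is regular, and
$\mu_N^{V^\var\varepsilon}\to\mu_N^V$ in total variation by dominated convergence. Moreover
$\partial\db V^\varepsilon\ge\kappa$ on $\{r+\varepsilon<|z|<R-\varepsilon\}$. We apply
\eqref{:21} on this smaller annulus and let $\varepsilon\to0$. \qed

\medskip\noindent{\em Proof of Theorem~\ref{l:22}.}
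Apply Lemma~\ref{l:32} to $F=\langle g\rangle$ and to the weight $\varphi_n$ built from
$V^\varepsilon$. For small $\varepsilon$, we have $h\ge\beta\kappa/2$ on the support of
$g$. Let $n\to\infty$, and then $\varepsilon\to0$. \qed

\section{Proof of Theorems \ref{l:23} and \ref{l:24}}\label{s:4}

\subsection{Deformation of the potential}

Let $U$ be a radial subharmonic $C^1$ function such that $0\le U(z)\le|z|^2$ and
$z\cdot\nabla U(z)$ is bounded. For $0<s\le1$, put
\[
V_s(z)=(1-s)U(z)+s|z|^2,\qquad G=\big\langle|z|^2-U\big\rangle\ge0 .
\]
Each $V_s$ satisfies (A), and $V_1=|z|^2$. Fix a number of particles $M$, and write $E_s$,
$\Var_s$, and $\Cov_s$ for moments under $\mu_M^{V_s}$. If $F$ is bounded or $F=G$, then
\begin{equation}\label{:41}
\frac d{ds}E_sF=-\frac\beta2\Cov_s(F,G).
\end{equation}
The next lemma shows that the deformation can be continued to very small $s$ at a
logarithmic cost.

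\begin{lemma}\label{l:41}
For $0<\varepsilon<1$,
\[
\int_\varepsilon^1(\Var_sG)^{1/2}\,ds\le CM\big(1+\log(1/\varepsilon)\big),
\]
where $C$ depends only on $\beta$.
\end{lemma}

\begin{proof}
Substitute $\z\mapsto u\z$ in the normalizing constant and differentiate at $u=1$. This
gives
\[
\frac\beta2\,E_s\langle z\cdot\nabla V_s\rangle=2M+\frac\beta2M(M-1).
\]
A radial subharmonic function is nondecreasing in $|z|$, so $z\cdot\nabla V_s\ge2s|z|^2$.
Hence $0\le E_sG\le CM^2/s$. By \eqref{:41} and integration by parts,
\[
\frac\beta2\int_\varepsilon^1s\Var_sG\,ds
=\varepsilon E_\varepsilon G-E_1G+\int_\varepsilon^1E_sG\,ds
\le CM^2\big(1+\log(1/\varepsilon)\big).
\]
The lemma follows from the Cauchy--Schwarz inequality and
$\int_\varepsilon^1ds/s=\log(1/\varepsilon)$.
\end{proof}

\subsection{Proof of Theorem \ref{l:23}}

We cut off the background at a total charge $q$ that confines $N$ particles but not $N+1$.
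Let
\[
q=N+\frac2\beta-\frac12,\qquad
U(z)=\begin{cases}|z|^2,&|z|^2\le q,\\ q+q\log(|z|^2/q),&|z|^2\ge q.\end{cases}
\]
This function has the properties required above, and $q>N$.

\begin{lemma}\label{l:42}
Let $\varepsilon=e^{-8N^3}$. For all sufficiently large $N$,
\[
\big\|\mu_{N+1}^{V_\varepsilon}-\mu_N^{V_\varepsilon}\big\|_{\sqrt N}\le Ce^{-N}.
\]
\end{lemma}

\begin{proof}
Put $V=V_\varepsilon$ and $L=e^{N^3}$. Since $V\ge U$,
\begin{equation}\label{:42}
e^{-\beta V(z)/2}\le e^{CN\log N}(1+|z|)^{-\beta q}.
\end{equation}

Consider first $N$ particles. We use \eqref{:42}, the inequality
$|z_j-z_k|\le(1+|z_j|)(1+|z_k|)$, and the identity $\beta(N-1-q)=-2-\beta/2$. They show
that the unnormalized density is at most
\[
e^{CN^2\log N}\prod_j(1+|z_j|)^{-2-\beta/2}.
\]
The normalizing constant is at least $e^{-CN^2\log N}$. To see this, place the particles
in $N$ discs of radius $c/N$ inside $D_1$, at mutual distance at least $c/N$. Hence, for
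large $N$,
\begin{equation}\label{:43}
\mu_N^V\big(\max_j|z_j|>L\big)\le e^{CN^2\log N}L^{-\beta/2}\le e^{-N^2}.
\end{equation}

Next, let $m(dw)=|w|^{\beta N}e^{-\beta V(w)/2}dw$, and let $\bar m=m/m(\C)$. We have
$\beta(N-q)=-2+\beta/2$. So \eqref{:42} gives $m(D_{L^2})\le e^{CN\log N}L^\beta$. On
$\{\sqrt q\le|w|\le\varepsilon^{-1/2}\}$ we have $V\le U+1$. Integration over this annulus
gives $m(\C)\ge e^{-CN}\varepsilon^{-\beta/4}=e^{-CN}L^{2\beta}$. Hence, for large $N$,
\begin{equation}\label{:44}
\bar m(D_{L^2})\le e^{-N^2}.
\end{equation}

Under $\mu_{N+1}^V$, let $w$ be the particle of largest modulus, and let $z_1,\dots,z_N$
be the others. Their joint law has a density with respect to $\mu_N^V\otimes\bar m$ that is
proportional to
\[
Y=1_{\{\max_j|z_j|\le|w|\}}\prod_{j=1}^N\Big|1-\frac{z_j}w\Big|^\beta .
\]
We always have $0\le Y\le4^N$. On the event $\{\max_j|z_j|\le L,\ |w|\ge L^2\}$ we have
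$|Y-1|\le CN/L$. By \eqref{:43} and \eqref{:44}, the mean of $|Y-1|$ under
$\mu_N^V\otimes\bar m$ is at most $Ce^{-N}$. The two joint laws are therefore within
$Ce^{-N}$ in total variation. On the same event, $w$ lies outside $D_{\sqrt N}$. This
proves the lemma.
\end{proof}

Let $r<\sqrt N$, and let $F$ be $\F_r$-measurable with $|F|\le1$. For every $s$ we have
$V_s=|z|^2$ on $D_{\sqrt N}$, and $G$ is $\T_{\sqrt N}$-measurable. Theorem~\ref{l:21} with
$\kappa=1$ gives
\[
|\Cov_s(F,G)|\le\omega\big(\sqrt{2\beta}\,(\sqrt N-r)\big)\,(\Var_sG)^{1/2}.
\]
Let $\varepsilon=e^{-8N^3}$. From \eqref{:41} and Lemma~\ref{l:41} we obtain
\[
\|\mu_M-\mu_M^{V_\varepsilon}\|_r\le CN^4\,\omega\big(\sqrt{2\beta}\,(\sqrt N-r)\big)
\qquad(M=N,\ N+1).
\]
Combining this with Lemma~\ref{l:42}, and enlarging $C$ to cover small $N$, we get
\begin{equation}\label{:45}
\|\mu_{N+1}-\mu_N\|_r\le CN^{9/2}e^{-\sqrt{2\beta}\,(\sqrt N-r)} .
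\end{equation}
The right-hand side is summable in $N$. So for each $r$, the restrictions of $\mu_N$ to
$\F_r$ converge in total variation. The limits are consistent in $r$, and they define a
point process $\mu$. Summing \eqref{:45} from $N$ to infinity gives \eqref{:23}. \qed

\subsection{Proof of Theorem \ref{l:24}}

We now take $U$ from \eqref{:24} and $M=N$. This $U$ also has the properties required for
Lemma~\ref{l:41}. Since $\partial\db U=(1+|z|^2/Q)^{-2}$, we have $\partial\db V_s\ge1/4$ on
$D_{\sqrt Q}$ for all $s$.

Put $R=N^{1/10}$. Fix a radial function $\zeta\in C_c^\infty(D_2)$ with $\zeta=1$ on $D_1$,
and split $G$ as
\[
G=G_1+G_2,\qquad G_1=\langle g\rangle,\qquad g(z)=\zeta(z/R)\,\big(|z|^2-U(z)\big).
\]
Taylor expansion of $U$ gives $|\nabla g|\le CR^3/N$. There are $N$ particles, so
Theorem~\ref{l:22} yields, for large $N$,
\[
\Var_sG_1\le CR^6/N=CN^{-2/5}.
\]
The function $G_2$ is $\T_R$-measurable. Let $F$ be $\F_r$-measurable with $|F|\le1$, where
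$r$ is fixed. Applying Theorem~\ref{l:21} to $F$ and $G_2$, we find for large $N$ that
\[
|\Cov_s(F,G)|\le CN^{-1/5}+e^{-cR}\big(1+(\Var_sG)^{1/2}\big).
\]
Let $\varepsilon=N^{-6}$. By \eqref{:41} and Lemma~\ref{l:41},
$\|\mu_N-\mu_N^{V_\varepsilon}\|_r\to0$.

The density of $\mu_N^{V_\varepsilon}$ with respect to $\sigma_N$ is proportional to
$e^{-\beta\varepsilon G/2}$, which is at most $1$. Under $\sigma_N$, the probability that
some particle lies outside $D_{N^2}$ is at most $NQ/N^4$. If none does, then
$\varepsilon G\le1/N$. Hence $\|\mu_N^{V_\varepsilon}-\sigma_N\|_r\to0$. Together with
Theorem~\ref{l:23}, this completes the proof. \qed

\section{Proof of Theorem \ref{l:11}}\label{s:5}

Part (1) is contained in Theorem~\ref{l:23}. For part (2) we need a moment bound.

\begin{lemma}\label{l:51}
The intensity of $\mu$ is $1/\pi$. For real radial $g\in C_c^\infty(\C)$,
\begin{equation}\label{:51}
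\Var_\mu\langle g\rangle\le\frac1{2\pi\beta}\int_\C|\nabla g|^2\,dz .
\end{equation}
In particular, the number of points in a bounded set has a finite second moment.
\end{lemma}

\begin{proof}
As $N\to\infty$, the intensity of $\sigma_N$ tends to $1/\pi$, and the function
$\partial\db U$ from \eqref{:24} tends to $1$. Both limits are locally uniform. So
Theorem~\ref{l:22} gives
\[
\limsup_{N\to\infty}\Var_{\sigma_N}\langle g\rangle\le\frac1{2\pi\beta}\int|\nabla g|^2\,dz .
\]
The indicator of a bounded set is dominated by such a function $g$. Hence the number of
points in a bounded set is bounded in $L^2(\sigma_N)$, and is uniformly integrable. The
claims follow from Theorem~\ref{l:24} and Fatou's lemma.
\end{proof}

\noindent{\em Proof of Theorem~\ref{l:11}.}
Each $\mu_N$ is invariant under rotations about the origin and under complex conjugation.
Hence so is $\mu$. Let $a\in\C$, and let $f\ge0$ be continuous with compact support. By
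the invariance of $\sigma_N$ under \eqref{:25},
\[
E_{\sigma_N}e^{-\langle f\rangle}=E_{\sigma_N}e^{-\langle f\circ T_a\rangle}.
\]
As $N\to\infty$, $f\circ T_a$ converges uniformly to $f(\cdot+a)$, with supports in a fixed
disc. The intensity of $\sigma_N$ is bounded. So Theorem~\ref{l:24} gives
$E_\mu e^{-\langle f\rangle}=E_\mu e^{-\langle f(\cdot+a)\rangle}$. Laplace functionals
determine the law, and thus $\mu$ is translation invariant. With Lemma~\ref{l:51}, this
proves (2).

For (3), suppose first that $F$ and $G$ are bounded, and that $G$ depends only on the
points in $D_{R'}\setminus D_R$ for some $R'$. Then \eqref{:12} follows from
Theorem~\ref{l:21} with $V=|z|^2$ and from (1). Such functions are dense in
$L^2(\F_r,\mu)$ and $L^2(\T_R,\mu)$ respectively. This proves (3).

Let $A\in\Tail(\Ss)$ and $B\in\F_r$. Then $A\in\T_R$ for every $R$. Letting $R\to\infty$ in
\eqref{:12}, we get $\mu(A\cap B)=\mu(A)\mu(B)$. The $\sigma$-fields $\F_r$ generate the
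Borel $\sigma$-field of $\Ss$. Hence $A$ is independent of itself, and (4) follows. \qed

\section{Proof of Theorems \ref{l:25} and \ref{l:26}}\label{s:6}

\subsection{Proof of Theorem \ref{l:25}}

For $x\in\mathbb Z^2$, let $S_x=x+[0,1)^2$. Let $f$ and $f'$ be real functions bounded by
$1$ that vanish off $S_x$ and $S_y$ respectively. Theorem~\ref{l:11}\,(2),\,(3) and
Lemma~\ref{l:51} give
\begin{equation}\label{:61}
|\Cov_\mu(\langle f\rangle,\langle f'\rangle)|\le Ce^{-c|x-y|}.
\end{equation}
In two dimensions there are radial functions $g_n\in C_c^\infty(\C)$ such that
$0\le g_n\le1$, $g_n=1$ on $D_n$, and $\int|\nabla g_n|^2dz\to0$. By \eqref{:61}, dominated
convergence, and \eqref{:51},
\[
\sum_y\Cov_\mu(\langle f\rangle,\langle1_{S_y}\rangle)
=\lim_{n\to\infty}\Cov_\mu(\langle f\rangle,\langle g_n\rangle)=0 .
\]
We take $f=1_{S_x\cap D_r}$ and sum over $x$. This gives
\[
\Var_\mu\langle1_{D_r}\rangle
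=-\sum_{x,y}\Cov_\mu\big(\langle1_{S_x\cap D_r}\rangle,\langle1_{S_y\setminus D_r}\rangle\big).
\]
A term can be nonzero only if $S_x$ meets $D_r$ and $S_y$ meets $D_r^c$. By \eqref{:61},
the sum is at most $C(1+r)$ in absolute value. \qed

\subsection{Proof of Theorem \ref{l:26}}

For $\s\in\Ss$, let $\mathfrak e_N(\s)$ be the law of the pair $(x,\s-\sqrt N\,x)$, where
$x$ is uniform in $D_1$ and $\s-y$ denotes the translate of $\s$ by $-y$. It is a
probability measure on $\overline{D_1}\times\Ss$. We use the following case of the theorem
of Lebl\'e and Serfaty \cite[Theorem 1]{LS}.

\smallskip\noindent
(LS) Under $\mu_N$, the measures $\mathfrak e_N$ satisfy a large deviation principle with
speed $N$ and a good rate function. The rate function vanishes exactly at the measures
$\pi^{-1}dx\,P^x(d\s)$ such that, for almost every $x\in D_1$, $P^x$ minimizes the free
energy among stationary point processes with intensity $1/\pi$.

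\smallskip\noindent
In particular a minimizer exists. Since $\mu_N$ is rotation invariant, so is the rate
function. Hence a rotation of a minimizer is again a minimizer.

Fix $f\in C_c^\infty(\C)$ with $f\ge0$. For $x\ne0$, put
\[
f_x(z)=f\big(e^{-i\arg x}(z-x)\big),\qquad
W=\int_{D_{\sqrt N}}e^{-\langle f_x\rangle}\,dx .
\]
The factor $e^{-i\arg x}$ makes $W$ rotation invariant. In the rest of this section,
constants may depend on $f$.

\begin{lemma}\label{l:61}
For each sufficiently small $\delta>0$ and all sufficiently large $N$,
\[
\mu_N\Big(\Big|\frac W{\pi N}-E_\mu e^{-\langle f\rangle}\Big|>\delta\Big)\le2e^{-c\delta^2N}.
\]
\end{lemma}

\begin{proof}
Since $f\ge0$ has bounded second derivatives, $|\nabla f|^2\le Cf$. Let
$F_x=e^{-\langle f_x\rangle}$, regarded as a function on $\C^N$. Its real Hessian
satisfies, for $\xi\in\C^N$,
\[
|D^2F_x[\xi,\xi]|\le CF_x\,(1+\langle f_x\rangle)\sum_{j:\,z_j\in\operatorname{supp}f_x}|\xi_j|^2
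\le C\sum_{j:\,z_j\in\operatorname{supp}f_x}|\xi_j|^2 .
\]
For each $z$, the set of $x$ with $z\in\operatorname{supp}f_x$ has area at most $C$.
Integrating in $x$, we get $|D^2W[\xi,\xi]|\le C\sum_j|\xi_j|^2$. By the same area bound
and the Cauchy--Schwarz inequality,
\[
\sum_j|\nabla_jW|^2\le C\int_{D_{\sqrt N}}F_x^2\,\langle|\nabla f_x|^2\rangle\,dx\le CN .
\]

Let $\varphi_n$ be built from $V=|z|^2$. There is $u_0>0$, independent of $N$ and $n$, with
the following property. For $|u|\le u_0$, the weight $\varphi_n-uW$ is admissible with
$h=\beta/4$, after normalization. By Lemma~\ref{l:32}, the variance of $W$ under the
corresponding measure is at most $CN$. This variance is the second derivative of
$u\mapsto\log E[e^{uW}]$, where $E$ is taken under $P_{\varphi_n}$. Letting $n\to\infty$, we
obtain
\[
E_{\mu_N}\exp\big(u(W-E_{\mu_N}W)\big)\le e^{Cu^2N}\qquad(|u|\le u_0).
\]
Theorems~\ref{l:23} and \ref{l:11}\,(2) give
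$E_{\mu_N}W/(\pi N)\to E_\mu e^{-\langle f\rangle}$. The lemma now follows from Markov's
inequality.
\end{proof}

Let $P$ be a minimizer, and let $P^x$ be $P$ rotated by the angle $\arg x$. By (LS), the
rate function vanishes at $\bar P=\pi^{-1}dx\,P^x(d\s)$. Consider the functional
\[
\Phi(\mathfrak e)=\int\exp\big(-\big\langle f(e^{-i\arg x}\,\cdot\,)\big\rangle(\s)\big)\,
\mathfrak e(dx,d\s).
\]
The integrand is bounded, and it is continuous where $x\neq0$. So $\Phi$ is continuous on
the set of measures whose first marginal is uniform. We have
$\Phi(\mathfrak e_N)=W/(\pi N)$ and $\Phi(\bar P)=E_Pe^{-\langle f\rangle}$. The large
deviation lower bound gives, for every $\delta>0$,
\[
\mu_N\Big(\Big|\frac W{\pi N}-E_Pe^{-\langle f\rangle}\Big|<\delta\Big)\ge e^{-o(N)} .
\]
Comparing this with Lemma~\ref{l:61}, we conclude that
$E_Pe^{-\langle f\rangle}=E_\mu e^{-\langle f\rangle}$. Since $f$ was arbitrary, $P=\mu$.
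\qed

\section{Examples related to random matrices}\label{s:7}

\begin{example}[Ginibre point process]
Let $\beta=2$. Then $\mu_N$ is the law of the eigenvalues of an $N\times N$ matrix with
independent standard complex Gaussian entries. The limit $\mu$ is the determinantal point
process with kernel $e^{z\bar w}$ with respect to $\pi^{-1}e^{-|z|^2}dz$.
Theorem~\ref{l:11}\,(4) recovers its tail triviality \cite{OO}, and (3) bounds the maximal
correlation between $\F_r$ and $\T_R$ by $\omega(2(R-r))$.
\end{example}

\begin{example}[Spherical ensemble]
For $\beta=2$, the process $\sigma_N$ is a dilate of the spectrum of $A^{-1}B$, where $A$
and $B$ are independent matrices as above \cite{Kri}. Theorem~\ref{l:24} extends its
convergence to the Ginibre point process to the whole range $0<\beta\le2$, with $\mu$ as
the limit.
\end{example}

\begin{example}[Radial normal matrix models]
For $\beta=2$, $\mu_N^V$ is the eigenvalue process of a random normal matrix with potential
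$V$. Theorem~\ref{l:21} applies to these models, and to their analogues with $\beta<2$,
whenever $V$ satisfies (A). The charge density $\partial\db V/\pi$ has to be bounded below
only on the separating annulus, so the droplet may have holes or several components.
\end{example}

\begin{remark}
We used $\beta\le2$ for the sign of the second term in \eqref{:34}, and we prove nothing
for $\beta>2$. Some restriction on $\beta$ is expected, because simulations indicate that
the gas crystallizes at low temperature. Rotation invariance entered through
Lemma~\ref{l:31}. We do not prove convergence at a fixed bulk point for non-radial
potentials.
\end{remark}

\end{document}
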